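\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\Kb}{\overline K}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\codim}{codim}

\title{Packing even directed circuits half-integrally}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that even directed cycles have the half-integral Erd\H os--P\'osa property: a digraph either has $k$ even directed cycles with no vertex on more than two of them, or has a set of at most $f(k)$ vertices meeting every even directed cycle. Gorsky, Kawarabayashi, Kreutzer, and Wiederrecht proved this with four in place of two, and showed that two cannot be replaced by one.

Our only structural tool is the Directed Grid Theorem, and every other step has polynomial cost. In particular, the recently announced polynomial bound for that theorem makes $f$ a polynomial. The proof is algebraic. It rests on generating functions in characteristic two that have degree at most two in every variable.
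\end{abstract}

\section{Introduction}

Erd\H os and P\'osa \cite{EP} showed that a graph without $k$ disjoint cycles has a bounded set of vertices meeting all its cycles. This duality fails for odd cycles. Reed \cite{Reed} restored it by allowing \emph{half-integral packings}, that is, families in which every vertex lies in at most two members.

\paragraph{Digraphs.}
The duality holds for directed cycles, or \emph{dicycles}, by a theorem of Reed, Robertson, Seymour, and Thomas \cite{RRST}. Masa\v r\'ik et al.\ \cite{MMPRS} gave a polynomial bound for its half-integral version. Kawarabayashi, Kreutzer, Kwon, and Xie \cite{KKKX} proved the half-integral property for odd dicycles using the Directed Grid Theorem \cite{KK}. The bound in the latter theorem was made elementary in \cite{HKMM}, and Campos et al.\ \cite{CILNS} have announced a polynomial one.

\paragraph{Even dicycles.}
Even dicycles are harder, since a closed walk of even length need not contain one. Detecting them in polynomial time was a long-standing problem, solved by Robertson, Seymour, and Thomas \cite{RST} and by McCuaig \cite{McC}. Building on that theory, Gorsky, Kawarabayashi, Kreutzer, and Wiederrecht \cite{GKKW} proved that every digraph has either $k$ even dicycles using each vertex at most four times, or a bounded set meeting all even dicycles. They also constructed digraphs with no two disjoint even dicycles and no small hitting set. To our knowledge, the cases of two and three uses per vertex have remained open.

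\paragraph{Our result.}
We obtain the optimal value.

\begin{theorem}\label{main}
There is a computable function $f$ such that, for every $k\ge1$, every digraph $D$ has
\begin{enumerate}
\item a half-integral packing of $k$ even dicycles, or
\item a set $S$ of at most $f(k)$ vertices such that $D-S$ has no even dicycle.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{poly}
If the Directed Grid Theorem holds with a polynomial bound, then the function $f$ in Theorem~\ref{main} can be chosen to be a polynomial.
\end{theorem}

The hypothesis of Theorem~\ref{poly} is exactly \cite[Theorem 1.1]{CILNS}. We keep the two statements apart because the authors of that preprint say that they have not yet checked their whole proof in detail. Theorem~\ref{main} does not depend on it. Both results follow from a local theorem with unconditional polynomial bounds, which is a half-integral counterpart of the local structure theorem of \cite{GKKW}. The terms are defined in Section~\ref{sec:not}.

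\begin{theorem}\label{local}
There is a polynomial $P(k)=O(k^{172})$ with the following property. If $D$ contains a cylindrical wall $W$ of order at least $P(k)$, then $D$ has a half-integral packing of $k$ even dicycles, or a set $Z$ of at most $P(k)/4$ vertices such that the $W$-component of $D-Z$ has no even dicycle.
\end{theorem}

The theorem of \cite{GKKW} comes with a fixed-parameter algorithm for its two outcomes. We do not claim such an algorithm for ours.

\subsection{Our approach}

Cutting a band out of a wall leaves a network, in which even dicycles through the band appear as linkages of the wrong sign. This sign is a quadratic function of the arcs used. Consequently, the generating function of such linkages is governed by three alternating forms, of degrees $0$, $2$, and $4$. After clearing denominators, their divided powers have degree at most two in every variable. This is the source of half-integrality.

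If a high divided power is nonzero, one of its monomials splits into a packing. Otherwise there are two possibilities. Either the top nonzero power vanishes on a subspace of small codimension, and deleting a few vertices kills it. Or the quartic form is a short sum of products of $2$-forms, whose own divided powers give a packing.

Several ideas have earlier origins. Our generating function is a relative of the permanent modulo four, studied by Valiant \cite{Val} and applied to even dicycles by Bj\"orklund, Husfeldt, and Kaski \cite{BHK}. Determinants count linkages as in Lindstr\"om \cite{Lin}. Section~\ref{sec:kill} uses Kempf's optimal filtrations \cite{Kempf}; see Derksen \cite{Der} for their connection with slice rank. Lemma~\ref{split} uses regularisation as in \cite{GT}, and Lemma~\ref{ten} uses transversality in the spirit of Colin de Verdi\`ere \cite{CdV}. The sparsification in Section~\ref{sec:global} follows the use of the cut-matching game in \cite{CC}.

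\subsection{The structure of the paper}

Section~\ref{sec:not} states a packing theorem for networks, which is proved in Sections~\ref{sec:count}--\ref{sec:split}. Section~\ref{sec:local} derives Theorem~\ref{local} from it. Section~\ref{sec:global} proves Theorems~\ref{main} and~\ref{poly}.

\section{Notation and statement of the network theorem}\label{sec:not}

Digraphs are finite and simple, paths are directed, and a \emph{linkage} is a set of disjoint paths. A packing may list a dicycle twice; replacing $k$ by $2k$ gives $k$ distinct dicycles.

\subsection{Walls}

A \emph{cylindrical wall of order $w$} consists of $w$ disjoint dicycles, the \emph{columns}, and $2w$ disjoint paths, the \emph{rows}. Each row meets each column in a path with at least one arc, whose ends are \emph{nails}. The rows occur in the same cyclic order on every column. They run alternately from the first column to the last and from the last to the first, meeting the columns in order. A \emph{rung} is the part of a row between consecutive columns.

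If $W\subseteq D$ has order $w$ and $|Z|<w$, the columns disjoint from $Z$ lie in one strong component of $D-Z$, the \emph{$W$-component}. A set $A$ is \emph{well-linked} if any two subsets $A_1,A_2$ of equal size are joined by a linkage of order $|A_1|$ from $A_1$ to $A_2$.

\begin{theorem}[Kawarabayashi and Kreutzer {\cite[Theorem 7.1]{KK}}, see also \cite{KKKX}]\label{grid}
There is a computable function $f_{\rm wall}$ such that, if $A$ is a well-linked set of size $f_{\rm wall}(w)$ in $D$, then $D$ has a cylindrical wall of order $w$ in which every set of $w$ nails has linkages of order $w$ to $A$ and from $A$.
\end{theorem}

\subsection{Networks}

A \emph{network} $N$ is a digraph with arc weights $\mathrm{wt}(e)\in\F_2$, \emph{sources} $s_1,\dots,s_n$, and \emph{sinks} $t_1,\dots,t_n$. These \emph{terminals} have degree at most one. No arc enters a source or leaves a sink. To \emph{trim} $N$ is to delete all arcs that lie on no source--sink walk.

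A \emph{configuration} $M$ is a vertex-disjoint union of source--sink paths and dicycles. Let $c(M)$ be its number of dicycles. Let $\inv(M)$ count the pairs of its paths whose sources and sinks come in opposite orders. The \emph{defect} of $M$ is
\[
\df(M)=\mathrm{wt}(M)+c(M)+\inv(M)\in\F_2,
\]
and $M$ is \emph{bad} if $\df(M)=1$. Thus a single dicycle is bad exactly when its weight is even. A \emph{witness} is a bad configuration consisting of one dicycle, or of one or two paths.

\begin{theorem}\label{network}
There is a polynomial $z(k)=O(k^{43})$ such that every network $N$ has a half-integral packing of $k$ witnesses, or a set $Z$ of at most $z(k)$ vertices such that $N-Z$, once trimmed, has no bad configuration.
\end{theorem}

\subsection{Forms}

Give each arc $e$ of $N$ two variables $x_e,y_e$. Let $\F$ be the algebraic closure of $\F_2(y)$, let $K=\F(x)$, and let $\Kb$ be its algebraic closure. Put $V=\Kb^{\,2n}$, with coordinates $\xi_1,\dots,\xi_n,\eta_1,\dots,\eta_n$.

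A \emph{form} is an element of the exterior algebra of $V^*$, which is commutative in characteristic two. A $d$-form is an alternating $d$-linear function on $V$. A product is evaluated by summing over all distributions of the arguments among its factors.

For $X$ of positive even degree, the \emph{divided power} $X^{(m)}$ is evaluated by summing over unordered partitions of the arguments into $m$ blocks. In coordinates, it is the sum of all products of $m$ distinct terms of $X$. For forms of positive degree we have the standard rules
\[
X^2=0,\qquad (X+Y)^{(m)}=\sum_iX^{(i)}Y^{(m-i)},\qquad (XY)^{(m)}=0\quad(m\ge2),
\]
whenever the divided powers are defined.

Let $\codim X$ be the least codimension of a subspace of $V$ on which $X$ vanishes. For a $2$-form this is at most its rank, and $X^{(m)}=0$ exactly when the rank is less than $2m$. Restriction to a subspace of codimension $c$ lowers the rank by at most $2c$.

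\section{Counting bad configurations}\label{sec:count}

Let $T$ be the adjacency matrix of $N$ with entries $x_e$. Put $\Delta=\det(I+T)$ and $g=(I+T)^{-1}$. Write $x^M=\prod_{e\in E(M)}x_e$. For vertex sets $A,B$ of equal size, Jacobi's complementary minor identity gives
\begin{equation}\label{jacobi}
\Delta\det g[A,B]=\sum_M x^M,
\end{equation}
where $M$ ranges over vertex-disjoint unions of dicycles and an $A$--$B$ linkage of order $|A|$.

For a configuration $M$, let $[M]=x^M\prod_{s_i\in M}\xi_i\prod_{t_j\in M}\eta_j$, and put
\[
\Psi=\sum_M[M],\qquad Q=\sum_{M\text{ bad}}[M].
\]
By \eqref{jacobi}, $\Psi=\Delta\sum_j\omega^{(j)}$ with $\omega=\sum_{i,j}g(s_i,t_j)\xi_i\eta_j$. In particular $\Psi$ is invertible. Set $\Phi=Q/\Psi$.

For an arc $e=uv$, let $g^0$ and $\Psi^0$ be the values at $x_e=0$, and define
\[
\gamma=g^0(v,u),\quad a=\sum_ig^0(s_i,u)\xi_i,\quad b=\sum_jg^0(v,t_j)\eta_j,\quad \rho=\frac{x_e}{1+\gamma x_e}.
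\]
The rank-one update formulas multiply $\Delta$ by $1+\gamma x_e$ and add $\rho ab$ to $\omega$. Hence
\begin{equation}\label{update}
\Psi=\Psi^0(1+\gamma x_e)(1+\rho ab)=\Psi^0\bigl(1+x_e(\gamma+ab)\bigr).
\end{equation}

\begin{lemma}\label{quad}
\begin{enumerate}
\item We have $\Phi=\Phi_0+\Phi_1+\Phi_2$, where $\Phi_d$ is a $2d$-form.
\item If $N$ has a bad configuration, or equivalently $\Phi\ne0$, then $N$ has a witness.
\item If $N$ has no terminals, then $Q$ vanishes wherever $I+T$ has corank at least three.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the non-terminals arbitrarily, followed by the terminals in order of index. Let $M$ use the sources $A$ and the sinks $B$. Let $\sigma$ send each vertex of $M-B$ to its successor and fix each unused non-terminal. The indicators $[\sigma(u)=v]$ are affine functions of the arc indicators of $M$. So the number of inversions of $\sigma$ is a polynomial of degree at most two in the arc indicators.

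Identifying $A$ with $B$ in order turns $\sigma$ into a permutation. Counting its cycles shows that its parity is $|E(M)|+c(M)+|A|+\inv(M)$. Since $|E(M)|$, $|A|$, and $\mathrm{wt}(M)$ are linear in the arc indicators, $\df$ has degree at most two. Also $\df(\emptyset)=0$. Thus there are constants $c_e,c_{ef}\in\F_2$ with
\[
Q=\Bigl(\sum_ec_ex_e\partial_e+\sum_{\{e,f\},\,e\neq f}c_{ef}x_ex_f\partial_e\partial_f\Bigr)\Psi .
\]
By \eqref{update}, $\partial_e\Psi=J_e\Psi$, where $J_e$ has components only in degrees $0$ and $2$. Hence $\partial_f\partial_e\Psi=(\partial_fJ_e+J_eJ_f)\Psi$, proving (1).

For (2), take the least $d$ with $\Phi_d\ne0$. The degree-$2d$ part of $Q$ is $\Phi_d\Delta\neq0$, so some bad configuration has $d\le2$ paths. One of its dicycles, or else the union of its paths, is a witness.

Without terminals, $\Psi=\Delta$. Its first and second derivatives are zero or minors omitting at most two rows. This gives (3).
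\end{proof}

Forms with coefficients in $\F[x,\Delta^{-1}]$ expand as power series in $x$. For such a form $X$ and a subnetwork $H$, let $X^H$ be obtained by setting the variables outside $H$ to zero. Then $\Phi^H$ is the form $\Phi$ of $H$.

Call $X$ \emph{balanced} if, in each of its terms $x^\mu\prod_{i\in A}\xi_i\prod_{j\in B}\eta_j$, the vector $\mu$ has net outflow $1$ at $s_i$ for $i\in A$, net outflow $-1$ at $t_j$ for $j\in B$, and net outflow $0$ elsewhere. Equivalently,
\[
X(\tau\cdot x)=D_\tau X(x)\qquad\text{for all }\tau\in(\F^*)^{V(N)}.
\]
Here $(\tau\cdot x)_{uv}=\tau_u\tau_v^{-1}x_{uv}$, and $D_\tau$ multiplies $\xi_i$ by $\tau_{s_i}$ and $\eta_j$ by $\tau_{t_j}^{-1}$. The $\Phi_d$ are balanced, as are the divided powers of $\Phi_1$ and $\Phi_2$.

Now suppose that $N$ is trimmed. Then $a$ and $b$ are nonzero, and so independent, for every arc. A form over $K$ is \emph{tame} if, for every arc $e$, it can be written as
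\[
X_0+\rho(aX_1+bX_2)+\rho^2abX_3
\]
with the $X_i$ independent of $x_e$. Products and divided powers of tame forms are tame, by the rules above.

\begin{lemma}\label{tame}
Let $N$ be trimmed, and put $\Phi_3=0$.
\begin{enumerate}
\item If $\Phi_{d+1}=0$, then $\Phi_d$ is tame.
\item A tame form has coefficients in $\F[x,\Delta^{-1}]$. Each nonzero coefficient contains a monomial in which every exponent is at most two.
\item Let $q_1,\dots,q_p$ be tame $2$-forms. If two points $x,x'$ with $\Delta\ne0$ differ in one coordinate, then every linear combination of the $q_j(x)-q_j(x')$ has rank at most four.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Q$ is affine in $x_e$ and $(1+\gamma x_e)^{-1}=1+\gamma\rho$, equation \eqref{update} gives
\[
\Phi=(Y+\rho Y')(1+\rho ab)
\]
with $Y,Y'$ independent of $x_e$. Let a subscript $d$ denote the component of degree $2d$. The coefficient of $\rho^2$ in $\Phi_{d+1}=0$ shows that $Y'_dab=0$. So $Y'_d$ lies in the ideal $(a,b)$. Now (1) follows from
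\[
\Phi_d=Y_d+\rho(Y'_d+Y_{d-1}ab)+\rho^2Y'_{d-1}ab .
\]

If $X$ is tame, each coefficient of $\Delta^2X$ is a polynomial of degree at most two in each variable separately. It is therefore a polynomial in all variables. Since $\Delta$ has constant term $1$, a monomial of least total degree in a coefficient of $X$ also occurs in $\Delta^2X$. This proves (2).

At generic points, all differences in (3) lie in $(a,b)$. Having rank at most four is a closed condition, so (3) follows.
\end{proof}

\section{Killing a form of small codimension}\label{sec:kill}

\begin{lemma}\label{kill}
Let $X$ be a balanced $d$-form with $d\geq1$ and $\codim X\le r$. There is a set $Z$ of at most $128d^6r^3$ vertices such that $X^{N-Z}=0$.
\end{lemma}

\begin{proof}
A \emph{weighting} of $X$ is a basis $v_1,\dots,v_{2n}$ of $V^*$ with reals $\lambda_1\ge\dots\ge\lambda_{2n}\ge0$ such that every term of $X$ in this basis has total weight at least $1$. This condition depends only on the filtration by the spaces $\langle v_i:\lambda_i\ge t\rangle$, $t>0$. The \emph{cost} is $\sum_i\lambda_i^2$. The least cost $c(X)$ is attained, because there are finitely many possible sets of terms. Moreover $c(X)\le r$.

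Any two filtrations have a common adapted basis. In that basis, the average of two weightings $\lambda,\lambda'$ is a weighting, of cost
\begin{equation}\label{mid}
\tfrac12\bigl(\|\lambda\|^2+\|\lambda'\|^2\bigr)-\tfrac14\|\lambda-\lambda'\|^2 .
\end{equation}
So the optimal filtration is unique.

Put $\varepsilon=1/(8d^3r)$. It suffices to show that, if $X\ne0$ and $c(X)\le r$, deleting some vertex lowers the cost by at least $\varepsilon^2/2$.

In the optimal weighting, $\lambda_1\ge1/d$, and at most $4d^2r$ weights are at least $1/(2d)$. Hence some $j$ has $\lambda_j\ge1/(2d)$ and $\lambda_j-\lambda_{j+1}\ge\varepsilon$, where $\lambda_{2n+1}=0$. Let $L=\langle v_1,\dots,v_j\rangle$.

By uniqueness, $L$ is fixed by $\operatorname{Aut}(\Kb/K)$, and substituting $\tau\cdot x$ for $x$ carries $L$ to $D_\tau L$. Taking $\tau$ constant shows that $L$ is the sum of its intersections with $\langle\xi\rangle$ and $\langle\eta\rangle$. By symmetry, assume that $L'=L\cap\langle\xi\rangle\neq0$.

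The ratios of the Pl\"ucker coordinates of $L'$ are purely inseparable over $K$. So, for some power $h$ of two, their $h$th powers are proportional to polynomials $u_A\in\F[x]$ without a common factor. Here $A$ ranges over sets of $\dim L'$ sources. The vectors $(u_A(\tau\cdot x))_A$ and $(u_A(x)\prod_{s\in A}\tau_s^h)_A$ are proportional. Both are primitive, so the factor is a constant.

It follows that there is one vector $\delta\in\mathbb Z^{V(N)}$ such that every monomial of every $u_A$ has net outflow $h\mathbf 1_A+\delta$. The entries of $\delta$ sum to $-h\dim L'$. Choose a vertex $z$ with $\delta(z)<0$.

\emph{Case 1: $z$ is a source $s_i$.} Net outflow at a source is nonnegative, so $s_i\in A$ whenever $u_A\ne0$. Thus $\xi_i\in L$. Choose an adapted basis containing $\xi_i$. As $X$ is balanced, $X^{N-z}$ is obtained by setting $\xi_i=0$. Project the other basis vectors accordingly and give $\xi_i$ weight zero. This lowers the cost by at least $1/(4d^2)\ge\varepsilon^2/2$.

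\emph{Case 2: $z$ is not a source.} Then every $u_A$ lies in the prime ideal of $\F[x]$ generated by the variables of the arcs at $z$. Let $\mathcal O$ be the local ring at this prime, with maximal ideal $\mathfrak m$. It contains the coefficients of $X$.

By Chevalley's extension theorem, the map setting these variables to zero extends from $\mathcal O$ to a place $\Kb\to\Kb\cup\{\infty\}$. For any such place, choose a basis over its valuation ring that is adapted to the optimal filtration, and reduce it. This gives a weighting of $X^{N-z}$ with the same weights. We find two places giving different reductions of $L'$, and hence of $L$.

Take any first place, and let $A$ index a nonzero Pl\"ucker coordinate of the reduced space. The element $u_A$ is not a unit in the unique factorisation domain $\mathcal O$. Since the polynomials have no common factor, some ratio $\theta=u_B/u_A$ is not in $\mathcal O$. It is then not integral over $\mathcal O$, so $(\mathfrak m,\theta^{-1})$ is a proper ideal of $\mathcal O[\theta^{-1}]$. Therefore a second place can be chosen to send $\theta^{-1}$ to zero. Its reduced space has $A$-coordinate zero.

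In a common basis, the two resulting weightings have different sets of $j$ heaviest vectors. Hence $\|\lambda-\lambda'\|^2\ge2\varepsilon^2$, and \eqref{mid} completes the proof.
\end{proof}

\section{Splitting a quartic form}\label{sec:split}

\subsection{Wide families}

Call $2$-forms $q_1,\dots,q_p$ \emph{$R$-wide} if every nontrivial $\Kb$-linear combination of them has rank greater than $R$.

\begin{lemma}\label{pairs}
Let $q_1,\dots,q_p$ be $4pl$-wide, and let $c_1,\dots,c_l\in\Kb^{\,p}$. There are pairs of vectors $(u_i,u_i')$, $i\le l$, with $(q_j(u_i,u'_i))_j=c_i$, such that vectors from different pairs are orthogonal for every $q_j$.
\end{lemma}

\begin{proof}
The common orthogonal space of fewer than $l$ chosen pairs has codimension at most $2p(l-1)$. The forms remain $p$-wide on it. In this space, the vectors $u$ for which the functionals $q_j(u,\cdot)$ are dependent lie in a union of radicals of codimension greater than $p$, parametrised by $\mathbb P^{p-1}$. So these functionals are independent for a generic $u$. We can then solve for $u'$.
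\end{proof}

We call these \emph{test pairs} with \emph{values} $c_i$.

\begin{lemma}\label{ann}
Let $q_1,\dots,q_p$ be $16p^2$-wide.
\begin{enumerate}
\item The products $q_iq_j$, $i<j$, are linearly independent. If $\sum_j\varphi_jq_j=0$ for $1$-forms $\varphi_j$, then all $\varphi_j$ vanish.
\item If $Y$ has degree $d\le3$ and $Yq_1\cdots q_p=0$, then $Y\in(q_1,\dots,q_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the products, evaluate on two test pairs whose values are unit vectors. For the second assertion of (1), evaluate on an arbitrary vector and a test pair in the common kernel of the $\varphi_j$.

We prove (2) by induction on $d$, assuming only $4p^2(d+1)$-wideness. Take test pairs $(u_j,u_j')$ whose values are the $p$ unit vectors. Their common orthogonal space $U$ has codimension at most $2p^2$. Evaluate $Yq_1\cdots q_p$ on these pairs and $d$ vectors of $U$. At most one $q_j$ can receive two vectors of $U$. Hence
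\[
Y|_U=\sum_jq_j\,Y(u_j,u_j',\cdot)|_U,
\]
where the sum is empty if $d\le1$. This settles $d=0$.

For $d>0$, enlarge $U$ one dimension at a time, keeping $Y|_U$ in the ideal. On the larger space, subtracting an element of the ideal leaves $\ell Y'$. Here $\ell$ is a $1$-form with kernel $U$, and $Y'$ is a $(d-1)$-form on $U$. Then $Y'q_1\cdots q_p$ vanishes on $U$, where the $q_j$ are $4p^2d$-wide. By induction $Y'$, and hence $\ell Y'$, lies in the ideal.
\end{proof}

\begin{lemma}\label{split}
Let $\Theta$ be a $4$-form, $m\ge1$, and $R\ge64m^2(m+1)$. Suppose that
\[
\Theta^{(m+1)}=0\qquad\text{and}\qquad\codim\Theta^{(m)}>11m^3+8m^2R.
\]
Then $\Theta=\sum_{j=1}^mq_jq_{j+m}$ for an $R$-wide family $q_1,\dots,q_{2m}$.
\end{lemma}

\begin{proof}
Choose $u_1,\dots,u_{4m}$ on which $\Theta^{(m)}$ is $1$. Let $U$ be the common kernel of the functionals $\Theta(u_i,u_j,u_l,\cdot)$. Its codimension is at most $11m^3$.

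Evaluate $\Theta^{(m+1)}=0$ on the $u_i$ and four vectors of $U$. Only partitions that keep those four vectors together, or split them into two pairs, contribute. Thus $\Theta|_U$ is a linear combination of pairwise products of the at most $8m^2$ forms $\Theta(u_i,u_j,\cdot,\cdot)|_U$.

While the span of these restrictions contains a nonzero form of rank at most $R$, replace $U$ by its radical. Each step lowers the dimension of the span. We finish with $U$ of codimension at most $11m^3+8m^2R$. The normal form for alternating matrices now gives $\Theta|_U=\sum_{j\le m'}q_jq_{j+m'}$, with an $R$-wide family of size $2m'\le8m^2$.

Since $\Theta^{(m)}|_U\ne0$, we have $m'\ge m$. If $m'>m$, then $2(m+1)$ test pairs show that $\Theta^{(m+1)}\ne0$. So $m'=m$.

Finally, enlarge $U$ one dimension at a time. On the larger space, write $\Theta=\sum_jq_jq_{j+m}+\ell Y$, where $\ell$ has kernel $U$, and $Y$ and the $q_j$ are forms on $U$. The equation $\Theta^{(m+1)}=0$ becomes $\ell Yq_1\cdots q_{2m}=0$. By Lemma~\ref{ann}, $Y=\sum_{j\le m}(\varphi_jq_{j+m}+\varphi_{j+m}q_j)$ for some $1$-forms $\varphi_j$. Replacing each $q_j$ by $q_j+\ell\varphi_j$ extends the decomposition. It cannot decrease any rank.
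\end{proof}

\subsection{From the factors to a packing}

For the next two lemmas, $N$ is trimmed and has maximum degree at most three. We assume that $\Theta=\Phi_2$ has a decomposition as in Lemma~\ref{split}, and put $p=2m$.

\begin{lemma}\label{transport}
If $R\ge16p^2+16$, the $q_j$ can be chosen tame and balanced.
\end{lemma}

\begin{proof}
By Lemma~\ref{ann}, the span $\mathcal Q$ of the $q_j$ is the space of $2$-forms annihilating $\Theta^{(m)}=q_1\cdots q_p$. In particular it is defined over $\F_2(x)$.

For a set $E$ of arcs, let $x^E$ have coordinates $x_e$ for $e\in E$ and $y_e$ otherwise. An automorphism of $\Kb$ takes $x$ to $x^E$. So $\Theta(x^E)$ also has an $R$-wide decomposition, with span $\mathcal Q^E$ defined over $\F(x_e:e\in E)$.

Let $e\notin E$, and let $U=\ker a\cap\ker b$ for this arc at $x^E$. Since $\Theta$ is tame, $\Theta(x^E)$ and $\Theta(x^{E+e})$ agree on $U$. Restriction to $U$ is injective on both $\mathcal Q^E$ and $\mathcal Q^{E+e}$, because its kernel consists of forms of rank at most four. By Lemma~\ref{ann}(2), the two images coincide.

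We obtain an isomorphism $\mathcal Q^E\to\mathcal Q^{E+e}$, defined over $\F(x_f:f\in E+e)$, that changes each form by rank at most four. By Lemma~\ref{ann}(1), it carries a decomposition of $\Theta(x^E)$ to one of $\Theta(x^{E+e})$. The isomorphisms for two different arcs commute, since the two possible images of a form differ by rank at most $16\le R$.

Choose a decomposition of $\Theta(y)$ over $\F$ and transport it to $x$. Call the resulting forms $q_j$. They do not depend on the order of the arcs. Taking $e$ last shows that $\bar q_j=q_j|_U$ is independent of $x_e$. Using a complement of $U$ independent of $x_e$, write
\[
q_j=\bar q_j+a\varphi_j+b\chi_j+c_jab
\]
with $1$-forms $\varphi_j,\chi_j$ on $U$. Let $j^*=j\pm m$ be the partner of $j$. The coefficients of $a$, $b$, and $ab$ in $\Theta$ are
\[
\sum_j\varphi_j\bar q_{j^*},\qquad\sum_j\chi_j\bar q_{j^*},\qquad\sum_jc_j\bar q_{j^*}+\sum_j\varphi_j\chi_{j^*}.
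\]
They are polynomials in $\rho$ of degrees at most $1$, $1$, and $2$. By Lemma~\ref{ann}(1), $\varphi_j$ and $\chi_j$ have degree at most $1$ in $\rho$. Then $c_j$ has degree at most $2$. So $q_j$ is tame.

Let $\tau$ differ from $1$ at only one vertex. Both $q_j(\tau\cdot x)$ and $D_\tau q_j(x)$ lie in $D_\tau\mathcal Q$, as $\Theta$ is balanced. The first differs from $q_j(x)$ by rank at most $12$, by Lemma~\ref{tame}(3). The second differs from $q_j(x)$ by rank at most $2$. Hence they are equal, and $q_j$ is balanced.
\end{proof}

Put $z_1=128\cdot2^6(12p^2)^3$. Let $l\ge kp(6z_1+1)$ be least such that $l+1$ is a power of two, and set $R(m,k)=4p^2l$. This exceeds the lower bounds on $R$ above, and is $O(k^{10})$ for $m\le k$.

\begin{lemma}\label{pack}
If $R\ge R(m,k)$, there are subnetworks $H_1,\dots,H_k$ with $\Theta^{H_i}\ne0$ such that every arc lies in at most two of them.
\end{lemma}

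\begin{proof}
Take the $q_j$ tame and balanced. Evaluation on $pl$ test pairs shows that the tame form $\prod_jq_j^{(l)}$ is nonzero. By Lemma~\ref{tame}(2), one of its coefficients contains a monomial $x^\mu$ with all exponents at most two.

Put $q_c=\sum_jc_jq_j$ for variables $c_1,\dots,c_p$. Our tame form is the coefficient of $(c_1\cdots c_p)^l$ in $q_c^{(pl)}$. Hence there are terms $\lambda_i(c)x^{\nu_i}$, $i\le pl$, in coefficients of $q_c$ such that $\sum_i\nu_i=\mu$ and $\prod_i\lambda_i$ contains $(c_1\cdots c_p)^l$. Here the $\lambda_i$ are linear forms over $\F$.

In degree $pl$, containing this monomial is equivalent to lying outside the ideal $(c_1^{l+1},\dots,c_p^{l+1})$. That ideal is invariant under linear changes of coordinates, since $l+1$ is a power of two. Consequently, for each nonzero $c\in\F^p$, at least $l$ of the $\lambda_i$ do not vanish at $c$.

We can thus greedily select $k$ disjoint groups of terms such that the linear forms in each group make up $6z_1+1$ disjoint bases. Let $H_i$ consist of the arcs occurring in the monomials of group $i$. Every arc lies in at most two $H_i$.

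Suppose that $\Theta^H=0$ for $H=H_i$. Let $\mathcal K_t$ be the span of those $c\in\Kb^{\,p}$ for which $q_c^H$ has rank at most $t$. We have $\mathcal K_{8p}\ne0$, as otherwise two test pairs would show that $\Theta^H\ne0$. So $\mathcal K_t=\mathcal K_{t+4}\ne0$ for some $t\le12p$.

By Lemma~\ref{tame}(3), $\mathcal K_t$ is invariant under every $\F$-automorphism of $\Kb$ that translates one $x_e$ by an element of $\F$ and fixes the other variables. The fixed field of these automorphisms is $\F$. Taking a reduced echelon basis, we find a nonzero $c\in\mathcal K_t\cap\F^p$. The form $q_c^H$ is balanced and has rank at most $12p^2$.

By Lemma~\ref{kill}, deleting at most $z_1$ vertices makes $q_c^H$ zero. These vertices meet at most $3z_1$ arcs, which occur in at most $6z_1$ monomials of the group. But more than $6z_1$ terms of the group have $\lambda(c)\ne0$. One of them survives, a contradiction.
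\end{proof}

\begin{proof}[Proof of Theorem~\ref{network}]
Replace each non-terminal by a binary in-tree and a binary out-tree whose roots are joined by an arc. Give the new arcs weight zero. This preserves configurations and their defects. We may therefore assume that every vertex has degree at most three, and has in-degree or out-degree at most one.

By Lemma~\ref{quad}(2), the first outcome then follows from $k$ subnetworks with $\Phi^H\ne0$ that use each arc at most twice. Assume that no such subnetworks exist. Trim $N$ now and after every deletion.

Suppose that $\Phi\neq0$. Let $X=\Phi_d$ be its highest nonzero component, which is tame. We cannot have $d=0$: a tame scalar is independent of every variable, while $\Phi_0$ vanishes at $x=0$.

Let $m$ be largest with $X^{(m)}\ne0$. By Lemma~\ref{tame}(2), a coefficient of $X^{(m)}$ contains a monomial with all exponents at most two. This monomial is a product of $m$ monomials from coefficients of $X$. Their supports are subnetworks with $X^H\neq0$, so $m<k$.

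If $d=2$, Lemmas~\ref{split} and~\ref{pack} imply that
\[
\codim X^{(m)}\le11m^3+8m^2R(m,k)=O(k^{12}).
\]
By Lemma~\ref{kill}, deleting $O(k^{42})$ vertices makes $X^{(m)}$ zero. Higher powers remain zero, so after fewer than $k$ rounds we have $\Phi_2=0$.

If $d=1$, then $X$ has rank less than $2k$, and deleting $O(k^3)$ vertices makes it zero. In total $O(k^{43})$ deletions give $\Phi=0$, and hence $Q=0$.
\end{proof}

\section{The local theorem}\label{sec:local}

\subsection{Cutting a wall open}

A \emph{slice} of a wall consists of some consecutive columns and the rungs between them. Let $W\subseteq D$ be a slice with $n$ columns and no even dicycle. Divide its rows into at least two intervals, each with at least $10n^2$ rows. Cutting every column at one arc between consecutive intervals partitions $W$ into \emph{bands}. A \emph{block} is the subgraph of $W$ on some, but not all, consecutive bands.

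The first and last vertices of the column segments of a block are its \emph{entries} and \emph{exits}. A block is acyclic. It can be drawn in a rectangle with the entries on top and the exits at the bottom, so linkages from entries to exits preserve the order of the columns.

Conversely, any one or two entries can be linked to equally many prescribed exits, using only the columns of these vertices and any four consecutive rows. Move one path after the other. Begin with the right-hand path unless it has to move left.

All paths in a block $Y$ from entry $j$ to exit $i$ have the same parity $\pi_{ji}$, because one return path in $W$ closes each of them to an odd dicycle. Exchanging the tails of two crossing paths gives $\pi_{ji}+\pi_{j'i'}=\pi_{ji'}+\pi_{j'i}$. Hence $\pi_{ji}=\pi^-_j+\pi^+_i$ for suitable $\pi_j^-,\pi_i^+\in\F_2$.

Let $G\subseteq D$ contain $Y$ and the column arcs entering and leaving it. The \emph{network of $G$ at $Y$} consists of $G-V(Y)$ and these column arcs, with entry $j$ renamed $t_j$ and exit $i$ renamed $s_i$. Start with weight $1$ on every arc. Add $\pi^-_j$ at the arc into $t_j$, and add $\pi^+_i+1$ at the arc out of $s_i$.

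\begin{lemma}\label{close}
Let $M$ be a configuration in this network. Let $\mathcal L$ be a linkage in $Y$ joining the entries used by $M$ to the exits used by $M$. The number of even dicycles in $M\cup\mathcal L$ is congruent to $\df(M)$ modulo two.
\end{lemma}

\begin{proof}
This number is congruent to the number of arcs plus the number of dicycles of $M\cup\mathcal L$. The number of arcs has parity $\mathrm{wt}(M)+|\mathcal L|$. Since $\mathcal L$ preserves order, the number of dicycles has parity $c(M)+|\mathcal L|+\inv(M)$.
\end{proof}

Forming the network discards the arcs outside $W$ that touch the block. The next lemma will let us find a block where this does no harm.

\begin{lemma}\label{ten}
Let $N$ be the network of $G$ at a band $B$, and let $S$ be a set of ten arcs of $G-V(B)$. Suppose that $N-S$ has a linkage of order ten from sources to the tails of $S$, one of order ten from the heads of $S$ to sinks, and three disjoint source--sink paths. If $G$ has an even dicycle, then it has one that omits an arc of $S$.
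\end{lemma}

\begin{proof}
Suppose not. View $G$ as a network without terminals, with all weights $1$. Its polynomial $Q$ equals $Q'\prod_{e\in S}x_e$, where $Q'\ne0$ does not involve the variables of $S$. We construct a point where $I+T$ has corank three.

Set the variables to zero on $S$ and on the arcs outside $W$ that touch $B$. Give the variables of $N-S$ generic values in $\F$. In the inverse matrix $g$ of $N-S$, consider the submatrices
\[
M=g[\text{sources},\text{sinks}],\quad A_1=g[\text{sources},\text{tails}],\quad A_2=g[\text{heads},\text{sinks}].
\]
By \eqref{jacobi}, $M$ has rank at least three, and $A_1,A_2$ have rank ten. Choose generic matrices $\alpha\in\F^{3\times n}$ and $\beta\in\F^{n\times3}$. Then $\alpha M\beta$ is invertible. For $e\in S$, let $E_e$ be the product of the corresponding column of $\alpha A_1$ and row of $A_2\beta$. These ten matrices are generic $3\times3$ matrices of rank one, so any nine are linearly independent.

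The transfer matrix of $B$, whose elements sum the weights of paths from entries to exits, can be made any $n\times n$ matrix. Indeed, a row with one active rung realises an elementary matrix on two neighbouring columns. Column arcs realise a diagonal matrix. Gaussian elimination with neighbouring rows and columns expresses any matrix using at most $4n^2$ such elementary factors and one diagonal factor. The $10n^2$ rows therefore suffice.

Choose the transfer matrix to be $J=\beta(\alpha M\beta)^{-1}\alpha$. A left kernel vector of $I+T$ is determined by its values at the exits, which form a row vector fixed by $MJ$. A right kernel vector is determined by its values at the entries, which form a column vector fixed by $JM$. These fixed spaces are the row space of $\alpha$ and the column space of $\beta$. So the corank is three. The corresponding kernel bases take the values $\alpha A_1$ at the tails and $A_2\beta$ at the heads.

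Near this point, let $F(x)$ be the $3\times3$ Schur complement of a maximal invertible submatrix of $I+T$. It vanishes at the point. Up to changes of bases, its derivative in $x_e$, $e\in S$, is $E_e$. By the formal implicit function theorem, we can solve $F=0$ for nine variables of $S$ as power series in all remaining variables.

Each of the nine series has a nonzero linear term in the tenth variable, because any nine $E_e$ are independent. Substituting them into $Q'\prod_{e\in S}x_e$ therefore gives a nonzero series. But $F=0$ means that the corank is three, contradicting Lemma~\ref{quad}(3).
\end{proof}

\subsection{Proof of Theorem~\ref{local}}

Let $z=z(13k)$, which we may assume is at least $k$, and put
\[
n=550z+90,\qquad L=550(2z+1)(4z+5),\qquad P(k)=10n^2L.
\]
Assume that $D$ has no half-integral packing of $k$ even dicycles. The wall contains $k$ disjoint slices with $n$ columns, so one of them has no even dicycle. From now on, $W$ denotes this slice. Divide it into $L$ bands, and call the arcs outside $W$ \emph{foreign}.

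\paragraph{A hitting set for each band.}
Apply Theorem~\ref{network} to the network of $D$ at a band $B$. Suppose that it gives a half-integral packing of $13k$ witnesses. Each witness has terminals on at most four columns, and shares such a column with at most twelve others. Choose $k$ witnesses sharing none.

Close each of them through $B$, using its own columns and four private rows. A vertex of $B$ lies on at most one column and one row. By Lemma~\ref{close}, we obtain a half-integral packing of $k$ even dicycles, a contradiction.

So there is a set $Z_B$ of at most $z$ vertices whose deletion leaves a network that, once trimmed, has no bad configuration. Replacing terminals by their neighbours, we may take $Z_B\subseteq V(D)\setminus V(B)$.

\paragraph{Choosing zones.}
Group the bands into $550(2z+1)$ \emph{sectors} of $4z+5$ consecutive bands. Let $B_j$ be the middle band of sector $j$, and write $Z_j=Z_{B_j}$. Each $Z_j$ meets at most $z$ sectors. Hence we can select $550$ sectors such that no selected $Z_j$ meets another selected sector. Only these are considered below.

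On each side of $B_j$, its sector contains two consecutive bands disjoint from $Z_j$. The \emph{zone} $Y_j$ is the block that contains $B_j$ and ends, on each side, with the nearer band of that pair. The two farther bands are its \emph{margins}. Put
\[
Z^+=\bigcup_jZ_j,\qquad Z=Z^+\setminus\bigcup_jV(Y_j).
\]
Then $|Z|\le550z\le P(k)/4$. The set $Z$ misses all zones and margins, and $Z_j\subseteq Z\cup V(Y_j)$. At least $90$ columns miss $Z^+$; call them \emph{free}.

We claim that $Z$ satisfies the theorem. Otherwise, choose an even dicycle $C$ in the strong component of $D-Z$ containing the free columns, with as few foreign arcs as possible. Put $G=C\cup(W-Z)$. Every even dicycle in $G$ contains a foreign arc, and so meets $C$. By minimality,
\begin{equation}\label{all}
\text{every even dicycle in $G$ contains all foreign arcs of $C$.}
\end{equation}

\paragraph{The foreign arcs of $C$ touch at most $541$ zones.}
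Otherwise, take a shortest subpath $C_0$ of $C$ whose foreign arcs touch at least $540$ zones. They touch at most $541$, so there is a band $B$ in a zone that they do not touch.

Along $C_0$ there are foreign arcs $e_1,\dots,e_{270}$, in this order, such that each $e_i$ has an end $v_i$ in a zone not touched by any earlier foreign arc. For $i\le90$, let $C_i$ be the subpath of $C_0$ from $v_{3i-2}$ to $v_{3i}$. These paths are disjoint, and $C_i$ contains $f_i=e_{3i-1}$.

Construct a walk from an exit of $B$ to the tail of $f_i$ as follows. Follow a private free column to the margin preceding the zone of $v_{3i-2}$. Continue inside this margin and zone to $v_{3i-2}$, and then follow $C_i$. If the walk returns to $B$, keep only its part from its last vertex in $B$.

These $90$ walks lie in the network of $G$ at $B$ and avoid all arcs $f_i$. Every vertex is on at most three of them. By Menger's theorem, $30$ of the tails are linked from sources. Symmetrically, using the vertices $v_{3i}$, ten of the corresponding $30$ heads are linked to sinks. Three free columns give three disjoint source--sink paths. Lemma~\ref{ten} now contradicts \eqref{all}.

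\paragraph{Reaching a contradiction.}
Fix a foreign arc $e$ of $C$, and let $U$ be the union of the zones and the free columns. In $D-Z$, take shortest paths from $U$ to the tail of $e$ and from the head of $e$ to $U$. Choose a zone $Y_j$ that is not touched by a foreign arc of $C$ and contains neither end of these paths in $U$.

Extend the two paths to free columns, if necessary through the zones containing their ends and the margins of those zones. Then follow the free columns to $B_j$. These walks avoid $Z_j$. So, in the network $N_j$ obtained from the network of $D$ at $B_j$ by deleting $Z_j$, the arc $e$ lies on a source--sink walk.

By Lemma~\ref{close}, $C$ gives a bad configuration in the network of $G$ at $Y_j$. By Lemma~\ref{quad}(2), that network has a witness. The witness avoids $Z_j$. If it consists of paths, close it inside $Y_j-Z_j$: use the first band to reach free columns and the last band to reach the required exits.

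In either case, we obtain an even dicycle $C'\subseteq G-Z_j$. No foreign arc of $C'$ touches $B_j$, and $e\in E(C')$ by \eqref{all}. If $C'$ meets $B_j$, it gives a bad linkage in $N_j$ by Lemma~\ref{close}. Otherwise it is a bad dicycle of $N_j$ through $e$. Both survive trimming, contrary to the choice of $Z_j$. \qed

\section{The global theorems}\label{sec:global}

Call $D$ \emph{$g$-concentrated} if, for every set $Z$ with $|Z|\le2g$, exactly one strong component $\beta(Z)$ of $D-Z$ contains an even dicycle. The following lemma combines two standard arguments; the second is Reed's \cite{Reed2}.

\begin{lemma}\label{conc}
\begin{enumerate}
\item If every $g$-concentrated digraph has a half-integral packing of $k$ even dicycles, then Theorem~\ref{main} holds with $f(k)=4kg$.
\item A $g$-concentrated digraph has a well-linked set $A$ with $|A|>g$ such that $|A\setminus\beta(Z)|\le|Z|$ whenever $|Z|\le g$.
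\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu$, with $1\le\nu<k$, be the maximum size of a half-integral packing of even dicycles in $D$. We find a hitting set of size at most $2g(2\nu-1)$ by induction on $\nu$. Since $D$ is not $g$-concentrated, deleting at most $2g$ vertices leaves either no even dicycle or two strong components containing one. In the latter case, divide the strong components into two classes, each containing an even dicycle. Their packing numbers are positive and sum to at most $\nu$. Induction proves (1).

The sets $\beta(Z)$ with $|Z|\le g$ intersect pairwise, since $\beta(Z\cup Z')\subseteq\beta(Z)\cap\beta(Z')$. Let $A$ be a smallest set meeting all of them. Then $|A|>g$.

If $|Y|<|A|$, the members of this family that miss $Y$ lie in one strong component $K_Y$ of $D-Y$. The set $Y\cup(A\cap K_Y)$ meets every member, so $|A\setminus K_Y|\le|Y|$. For $|Y|\le g$ we have $K_Y=\beta(Y)$. In general, $K_Y$ meets every subset of $A$ larger than $Y$. Thus $A$ is well-linked by Menger's theorem.
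\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $w=P(k)$ and $g=\max\{w,f_{\rm wall}(w)\}$. Suppose that $D$ is $g$-concentrated and has no half-integral packing of $k$ even dicycles. Take $A$ from Lemma~\ref{conc}, a wall $W$ from Theorem~\ref{grid}, and $Z$ from Theorem~\ref{local}.

Choose one nail on each column and link these nails to $A$. At most $|Z|$ of the $w$ paths meet $Z$. At most $|Z|$ start on a column meeting $Z$, and at most $|Z|$ end outside $\beta(Z)$. Since $3|Z|<w$, the $W$-component reaches $\beta(Z)$ in $D-Z$. Symmetrically, it is reached from $\beta(Z)$. So the two coincide, contrary to the choice of $Z$. Lemma~\ref{conc}(1) completes the proof.
\end{proof}

The polynomial grid theorem in \cite{CILNS} does not specify where its grid lies relative to a given well-linked set. We compensate by first passing to a suitable subgraph. We use three known facts.

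\begin{itemize}
\item In the \emph{cut-matching game} on a set of even size $t$, one player repeatedly chooses a bisection, and the other a perfect matching across it. The first player can ensure that, after $O(\log^2t)$ rounds, the multigraph formed by the matchings has edge expansion at least $1/2$ \cite{KRV}.
\item Suppose that, after deleting any set of at most $s$ vertices, some strong component contains more than half of a fixed set $X$. These components form a haven, so the directed treewidth is at least $s-1$ \cite{JRST}.
\item A cylindrical grid of order $w$ as a butterfly minor yields a cylindrical wall of order $\Omega(w)$ as a subgraph \cite{KK,HKMM}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{poly}]
Let $g\ge P(k)$ be even. Suppose that $D$ is $g$-concentrated and has no half-integral packing of $k$ even dicycles. By Lemma~\ref{conc}(1), it suffices to bound $g$ by a polynomial in $k$. Let $X$ consist of $g$ vertices of the set $A$ from Lemma~\ref{conc}(2).

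\emph{An Eulerian subgraph.} Play the cut-matching game on $X$. For each bisection, choose a linkage in each direction, and answer with the matching given by the first. The sum of these linkages is an Eulerian multidigraph $H$ with out-degrees at most $r=O(\log^2g)$. Let $d(U)$ count the arcs of $H$ leaving $U$, which equals the number entering $U$. Then
\begin{equation}\label{exp}
d(U)\ge\tfrac14\min\{|X\cap U|,|X\setminus U|\}.
\end{equation}
Put $\ell=rP(k)$ and $w=200\ell^2$. We may assume that $g>100\ell$, since otherwise $g$ is already polynomially bounded.

Call $U$ \emph{small} if $d(U)\le\ell$ and $|U\cap X|\le4\ell$. Say that $U$ \emph{captures} a wall of order $w$ in $H$ if it contains all but at most $2\ell$ columns. If $d(U)\le\ell$, then $U$ or its complement captures the wall. Indeed, the rows and columns having no arc across the cut form a connected graph.

Every such wall $W$ is captured by a small set. To see this, take $Z$ from Theorem~\ref{local}. In $D-Z$, either the set of vertices reachable from the $W$-component, or the set of vertices reaching it, misses $\beta(Z)$. That set $U$ captures $W$, and it satisfies $d(U)\le r|Z|$ and $|U\cap X|\le|Z|$.

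Choose a family of small sets capturing all walls of order $w$, with minimum total size. Its members are disjoint. For if $U,U'$ intersect, then
\[
d(U\setminus U')+d(U'\setminus U)\le d(U)+d(U'),
\]
so we may assume that $U\setminus U'$ is small. Every wall captured by $U$ is captured by $U'$ or by $U\setminus U'$. Replacing $U$ by $U\setminus U'$ contradicts minimality.

\emph{Removing the walls.} The \emph{ports} of a member $U$ are its vertices in $X$ and its ends of arcs across the cut. There are at most $6\ell$ ports. Obtain $H'$ by replacing each $H[U]$ with an arc-minimal subgraph that preserves reachability between its ports.

Suppose that $H'$ contains a wall of order $w$, captured by a member $U$. Let $W'$ consist of its columns inside $U$ and the portions between these columns of its rows inside $U$. Any vertex of $W'$ reaches any other using at most two columns and three rows.

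For each of the at most $36\ell^2$ ordered pairs of ports joined in $H'[U]$, choose a path. Replace its part between its first and last vertex on $W'$ by such a route. Some row and some column of $W'$ are used by none of the routes. An arc common to them can be deleted, contradicting minimality. So $H'$ has no wall of order $w$.

\emph{Large directed treewidth.} Let $|Y|\le g/(100\ell)$. Let $F$ consist of the arcs of $H$ across members meeting $Y$, together with the arcs at the remaining vertices of $Y$. Then $|F|\le2\ell|Y|\le g/50$.

Apply \eqref{exp} to the initial segments of a topological order of the strong components of $H-F$. Each contains at most $4|F|$ or at least $g-4|F|$ vertices of $X$. Hence one component contains at least $g-8|F|>g/2$ of them. It avoids $Y$ and all members meeting $Y$. Since reachability between ports is preserved, its vertices of $X$ lie in one strong component of $H'-Y$.

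Thus $H'$ has directed treewidth at least $g/(100\ell)-2$, but no wall of order $200\ell^2$. The polynomial Directed Grid Theorem gives $g\le\ell^{O(1)}=(k\log g)^{O(1)}$. Therefore $g\le k^{O(1)}$.
\end{proof}

\paragraph{Odd dicycles.}
The proofs apply to odd dicycles after three changes: put $\df(M)=\mathrm{wt}(M)$, omit the additional $1$ on the source arcs in Section~\ref{sec:local}, and exchange ``even'' and ``odd'' for dicycles. The defect is then linear, and Lemma~\ref{close} just counts arcs. So a polynomial Directed Grid Theorem also gives the polynomial bound asked for in \cite{KKKX}.

\begin{thebibliography}{99}\small
\bibitem{BHK} A. Bj\"orklund, T. Husfeldt, and P. Kaski. The shortest even cycle problem is tractable. STOC 2022.
\bibitem{CILNS} V. Campos, A. Ibiapina, R. Lopes, R. Nogueira, and I. Sau. Toward a human-friendly proof of a polynomial bound for the Directed Grid Theorem. arXiv:2611.34710.
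\bibitem{CC} C. Chekuri and J. Chuzhoy. Degree-3 treewidth sparsifiers. SODA 2015.
\bibitem{CdV} Y. Colin de Verdi\`ere. Sur un nouvel invariant des graphes et un crit\`ere de planarit\'e. \emph{J. Combin. Theory Ser. B} 50 (1990).
\bibitem{Der} H. Derksen. The $G$-stable rank for tensors and the cap set problem. \emph{Algebra Number Theory} 16 (2022).
\bibitem{EP} P. Erd\H os and L. P\'osa. On independent circuits contained in a graph. \emph{Canad. J. Math.} 17 (1965).
\bibitem{GKKW} M. Gorsky, K. Kawarabayashi, S. Kreutzer, and S. Wiederrecht. Packing even directed circuits quarter-integrally. STOC 2024; arXiv:2311.16816.
\bibitem{GT} B. Green and T. Tao. The distribution of polynomials over finite fields, with applications to the Gowers norms. \emph{Contrib. Discrete Math.} 4 (2009).
\bibitem{HKMM} M. Hatzel, S. Kreutzer, M. G. Milani, and I. Muzi. Cycles of well-linked sets II: an elementary bound for the Directed Grid Theorem. arXiv:2602.11716.
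\bibitem{JRST} T. Johnson, N. Robertson, P. D. Seymour, and R. Thomas. Directed tree-width. \emph{J. Combin. Theory Ser. B} 82 (2001).
\bibitem{KK} K. Kawarabayashi and S. Kreutzer. The directed grid theorem. STOC 2015; full version arXiv:1411.5681.
\bibitem{KKKX} K. Kawarabayashi, S. Kreutzer, O. Kwon, and Q. Xie. A half-integral Erd\H os--P\'osa theorem for directed odd cycles. SODA 2023; arXiv:2007.12257.
\bibitem{Kempf} G. R. Kempf. Instability in invariant theory. \emph{Ann. of Math.} 108 (1978).
\bibitem{KRV} R. Khandekar, S. Rao, and U. Vazirani. Graph partitioning using single commodity flows. \emph{J. ACM} 56 (2009).
\bibitem{Lin} B. Lindstr\"om. On the vector representations of induced matroids. \emph{Bull. London Math. Soc.} 5 (1973).
\bibitem{MMPRS} T. Masa\v r\'ik, I. Muzi, M. Pilipczuk, P. Rz\k{a}\.zewski, and M. Sorge. Packing directed cycles quarter- and half-integrally. arXiv:1907.02494.
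\bibitem{McC} W. McCuaig. P\'olya's permanent problem. \emph{Electron. J. Combin.} 11 (2004).
\bibitem{Reed2} B. Reed. Introducing directed tree width. \emph{Electron. Notes Discrete Math.} 3 (1999).
\bibitem{Reed} B. Reed. Mangoes and blueberries. \emph{Combinatorica} 19 (1999).
\bibitem{RRST} B. Reed, N. Robertson, P. Seymour, and R. Thomas. Packing directed circuits. \emph{Combinatorica} 16 (1996).
\bibitem{RST} N. Robertson, P. D. Seymour, and R. Thomas. Permanents, Pfaffian orientations, and even directed circuits. \emph{Ann. of Math.} 150 (1999).
\bibitem{Val} L. G. Valiant. The complexity of computing the permanent. \emph{Theoret. Comput. Sci.} 8 (1979).
\end{thebibliography}

\end{document}
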